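\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\cU}{\mathcal U}
\def\co{\colon\thinspace}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title{Lagrangian surgery in every index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that if a double point of an $n$-dimensional Lagrangian immersion bounds a disc of area zero and index $p$, with $0<p<n$, then it can be exchanged for a connected summand $S^p\times S^{n-p}$. We deduce an $h$-principle for closed Lagrangian embeddings which does not enlarge the fundamental group. In particular, for a generic symplectic form on a closed simply connected manifold of dimension at least $10$ with $b_2\geq 3$, every finitely presented group is the fundamental group of a closed Lagrangian. We also construct simply connected exact Lagrangians in plumbings which have homology in degrees where none of the cores do.
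\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In \cite{gromov}, Gromov proved that a closed Lagrangian in $\bC^n$ has non-zero first Betti number, and Seidel later showed in \cite{seidel} that a closed Lagrangian in $\bC P^n$ cannot be simply connected either. The general methods for constructing Lagrangians point in the same direction. One first produces an immersion using the $h$-principle \cite{PDR,lees}, and then removes its double points by the surgery of Lalonde--Sikorav and Polterovich \cite{LS,polterovich}. Each double point contributes a free factor to the fundamental group, and at least one such factor survives even in the very economical construction of Ekholm, Eliashberg, Murphy and Smith \cite{EEMS}.

One outcome of this paper is that, in a large class of symplectic manifolds, the fundamental group of a Lagrangian is subject to no restriction. We say that a connected symplectic manifold $(M,\omega)$ has \emph{dense periods} if
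\begin{equation}\label{eq:dense}
\{\omega(A) \mid A\in\pi_2(M),\ c_1(A)=0\}\ \text{ is dense in }\bR.
\end{equation}

\begin{thm}\label{thm:groups}
If $M$ has dense periods and dimension at least $10$, then every finitely presented group is the fundamental group of a closed embedded Lagrangian in $M$. In particular, $M$ contains a simply connected closed Lagrangian.
\end{thm}

\begin{rem}
If $M$ is closed and simply connected, and the kernel of $c_1$ has rank at least $2$, then \eqref{eq:dense} holds whenever $[\omega]$ avoids a countable union of hyperplanes. This covers generic forms whenever $b_2(M)\geq3$, for example on a product of $2$-spheres, and generic K\"ahler classes on simply connected Calabi--Yau manifolds with $b_2\geq 2$. The Lagrangians we construct are null-homotopic, so by Moser's argument they persist under small changes of $\omega$. For each group, the conclusion therefore holds for an open and dense set of symplectic forms on such a manifold.
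\end{rem}

The construction is suggested by Abouzaid's model for the Fukaya category of a plumbing \cite{abouzaid}. For an immersed Lagrangian $Q^n$ which bounds no area, that model adjoins to $H^*(Q)$ two classes for each double point. They have complementary degrees $p$ and $n-p$, and their product is the top class. Taking the connected sum with $S^p\times S^{n-p}$ has the same effect on cohomology. For $p=1$, this coincidence is explained by ordinary Lagrangian surgery. Our main result provides a corresponding construction for all $0<p<n$; the area and index of a disc are recalled in Definition \ref{def:disc}.

\begin{thm}\label{thm:surgery}
Let $\iota\co L\to M$ be a self-transverse Lagrangian immersion of a closed manifold of dimension $n\geq3$. Assume that a double point $b$ bounds a disc of area $0$ and index $p$, with $0<p<n$. Then there is a Lagrangian immersion
\begin{equation}
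\iota'\co L\,\#\,(S^p\times S^{n-p})\to M
\end{equation}
whose double points are those of $\iota$ other than $b$. It agrees with $\iota$ outside a ball in $L$ containing no preimage of the other double points, and is homotopic to the composition of $\iota$ with the collapse map.
\end{thm}

\begin{rem}
The closest earlier construction is Haug's antisurgery \cite{haug}, which builds on the handles of \cite{ALP,rizell}. It collapses an isotropic disc with boundary on a Lagrangian, thereby creating a double point. Haug describes the inverse operation, which can be performed when the immersion is already known to contain a specific model around an immersed sphere through the double point. This handle is one step in our proof. The content of Theorem \ref{thm:surgery} is that a condition on two numbers, attached to a homotopy class of discs, suffices to carry out such a surgery. Our arguments use no holomorphic curves, and we do not compare $\iota$ and $\iota'$ as objects of a Fukaya category.
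\end{rem}

Theorem \ref{thm:groups} comes from an $h$-principle which applies to every homotopy class of maps. Let $N\geq0$ generate $c_1(\pi_2(M))$, and fix an integer $2\leq p\leq n-2$ congruent to $2$ modulo $2N$; the value $p=2$ is always allowed. Given a map $f\co L\to M$ from a closed connected $n$-manifold, we write $L_k$ for the connected sum of $L$ with $k$ copies of $S^p\times S^{n-p}$, and $f_k\co L_k\to M$ for the composition of $f$ with the collapse map.

\begin{thm}\label{thm:h}
Let $M$ be simply connected, with dense periods and of dimension $2n\geq8$. If some $f_k$ is homotopic to a Lagrangian embedding, then
\begin{equation}\label{eq:formal}
f^*[\omega]=0\quad\text{and}\quad f^*TM\cong TL\otimes\bC.
\end{equation}
Conversely, assume that \eqref{eq:formal} holds.
\begin{enumerate}
\item If $n$ is even, $L$ is oriented, and $k\geq1$, then $f_k$ is homotopic to a Lagrangian embedding if and only if
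\begin{equation}\label{eq:euler}
f_*[L]\cdot f_*[L]=(-1)^{n/2}\chi(L_k).
\end{equation}
\item If $n$ is odd or $L$ is not orientable, then $f_k$ is homotopic to a Lagrangian embedding for all odd $k\geq1$, or for all even $k\geq2$.
\end{enumerate}
\end{thm}

The proof combines Theorem \ref{thm:surgery} with the Lagrangian caps of Eliashberg and Murphy \cite{caps}, which we use in the same way as \cite{EEMS}. The theorems of Gromov and Seidel show that the hypothesis on periods cannot simply be dropped. Some hypothesis on the topology of the Lagrangian is also needed, since the theorem of Viterbo and Eliashberg \cite{EGH} excludes negatively curved Lagrangians of dimension at least $3$ from uniruled manifolds.

Finally, we return to plumbings. Abouzaid and Smith proved in \cite{AS} that, in dimension at least $6$, the graded exact Lagrangians in a plumbing of two cotangent bundles are generated by the cores, and they observed that the argument extends to trees. For two spheres, they deduced that every such Lagrangian is a homology sphere. One might expect more generally that a simply connected exact Lagrangian is homotopy equivalent to a connected sum of cores. This fails for three components.

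\begin{thm}\label{thm:plumbing}
Let $Q=S^k\times S^l$ with $2\leq k<l$, and let $M$ be obtained by plumbing $T^*Q$ with two copies of $T^*S^{k+l}$ at distinct points. Then $M$ contains an embedded exact Lagrangian diffeomorphic to
\begin{equation}
Q\,\#\,Q\,\#\,(S^{l-k+1}\times S^{2k-1}).
\end{equation}
\end{thm}

For $Q=S^2\times S^4$, the plumbing and all its cores have homology only in even degrees, while the Lagrangian has a summand $S^3\times S^3$.

The difficulty in proving Theorem \ref{thm:surgery} is to find room for the new summand, given only a two-dimensional disc. We construct a model immersion which is invariant under a conformally symplectic flow contracting $\bC^n$ onto an isotropic plane. Any compactly supported modification of the model can then be compressed into a thin neighbourhood of an isotropic disc. Section \ref{sec:model} finds a modification which is embedded, and Section \ref{sec:implant} shows that the area and the index are the only obstructions to finding such a neighbourhood in $M$.

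\section{Discs at a double point}\label{sec:discs}

We identify $T^*\bR^n$ with $\bC^n$ using the coordinates $q+i\xi$, so that $\omega=\sum dq_j\wedge d\xi_j$. The Maslov index is normalised so that the loop $e^{i\theta}\bR$, $0\leq\theta\leq\pi$, has index $1$. It may be computed by counting, with signs, crossings with the cycle of Lagrangian planes which are not transverse to the vertical $i\bR^n$. An immersion is \emph{self-transverse} if its only multiple points are transverse double points.

Given transverse Lagrangian subspaces $\Lambda$ and $\Lambda'$, choose linear symplectic coordinates in which they are $\bR^n$ and $i\bR^n$. We call the path $e^{i\theta}\bR^n$, $0\leq\theta\leq\pi/2$, the \emph{positive turn} from $\Lambda$ to $\Lambda'$. Its homotopy class does not depend on the coordinates, because the stabiliser $GL_n(\bR)$ of the pair retracts to $O(n)$, which preserves the path.

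\begin{lem}\label{lem:turn}
Let $A_0$ and $A_1$ be symmetric matrices with invertible difference. The number of crossings of the positive turn from the graph of $A_0$ to the graph of $A_1$ equals the number of negative eigenvalues of $A_1-A_0$.
\end{lem}

\begin{proof}
After a linear symplectomorphism preserving the vertical, $A_0=0$ and $A_1$ is diagonal with entries $\pm1$. In each factor, the turn rotates the real line counterclockwise by $\pi/4$ or by $3\pi/4$, and meets the vertical only in the second case.
\end{proof}

\begin{defin}\label{def:disc}
Let $b$ be a transverse double point of $\iota\co L\to M$. A {\bf disc at $b$} consists of a path $c$ in $L$ from one preimage of $b$ to the other, and a piecewise smooth map $u\co D^2\to M$ with boundary $\iota\circ c$. Its {\bf area} is $\omega(u)=\int u^*\omega$. Its {\bf index} $\mu(u)$ is the Maslov index, in a symplectic trivialisation of $u^*TM$, of the loop obtained by following the tangent planes of $L$ along $c$ and returning to the initial plane by a positive turn.
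\end{defin}

Both numbers depend only on the homotopy class of $(u,c)$. If $\bar u$ is the disc with the opposite orientation and $A\in\pi_2(M)$, then
\begin{align}
\omega(\bar u)&=-\omega(u), & \mu(\bar u)&=n-\mu(u),\label{eq:reverse}\\
\omega(u\#A)&=\omega(u)+\omega(A), & \mu(u\#A)&=\mu(u)+2c_1(A).\label{eq:sphere}
\end{align}
For the first line, note that the positive turns from $\Lambda$ to $\Lambda'$ and back form a loop of index $n$.

\begin{lem}\label{lem:cusp}
Consider a Lagrangian in $T^*\bR^n$ with two sheets, the graphs of $dF_+$ and $dF_-$, joined along a cusp edge near which $F_+>F_-$. Let $b$ lie over a non-degenerate critical point of $F_+-F_-$ of Morse index $j$. A disc whose boundary leaves $b$ along the first sheet, crosses the cusp edge, and returns along the second has index $j+1$.
\end{lem}

\begin{proof}
The positive turn contributes $j$ crossings by Lemma \ref{lem:turn}. The only other crossing is at the cusp edge. It is modelled on the curve $\theta^2+i\theta$ with $\theta$ decreasing, and is therefore positive.
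\end{proof}

We shall also need to remove a small amount of area.

\begin{lem}\label{lem:area}
There is a constant $\eta>0$, depending only on $\iota$ in a neighbourhood of $b$, with the following property. If $u$ is a disc at $b$ with $|\omega(u)|<\eta$, then $\iota$ can be deformed in this neighbourhood, through Lagrangian immersions with the same double points, so that $u$ is deformed to a disc of area $0$ and the same index.
\end{lem}

\begin{proof}
Choose a Darboux chart in which the image of $\iota$ is $\bR^n\cup i\bR^n$. Let $\chi$ be a function on $\bR^n$ with small support, equal to $1$ near the origin. For $|a|$ less than some $\eta$, the modified part of the graph of $a\,d\chi$ lies in the chart, and this graph meets $i\bR^n$ only at the origin. Substituting it for $\bR^n$ changes the integral of $\xi\,dq$ along the boundary of $u$, and hence the area, by $\pm a$.
\end{proof}

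\section{A conical model for the surgery}\label{sec:model}

Throughout this section, we fix $2\leq p\leq n-1$.

\subsection{A cubic generating family}
Write points of $\bR^n$ as
\[
q=(v,w,x,y)\in\bR\times\bR\times\bR^{p-1}\times\bR^{n-p-1}.
\]
For $\epsilon\geq0$, consider the generating family with one auxiliary variable $t$ given by
\begin{equation}
G_\epsilon(q,t)=v\Big(\frac{t^3}{3}-t\Big)+wt^2+t\,(|x|^2-|y|^2-\epsilon).
\end{equation}
Its fibrewise critical set is the regular hypersurface
\begin{equation}\label{eq:Z}
Z_\epsilon=\{(q,t)\mid v(t^2-1)+2wt=\epsilon-|x|^2+|y|^2\}.
\end{equation}
Set $\lambda=-2tv+(t^2-1)w$. On $Z_\epsilon$ we have
\begin{equation}\label{eq:R}
R(t)\begin{pmatrix}v\\ w\end{pmatrix}=\begin{pmatrix}\epsilon-|x|^2+|y|^2\\ \lambda\end{pmatrix},
\qquad
R(t)=\begin{pmatrix}t^2-1&2t\\-2t&t^2-1\end{pmatrix}.
\end{equation}
Since $\det R(t)=(t^2+1)^2$, the functions $(t,\lambda,x,y)$ identify $Z_\epsilon$ with $\bR^n$. The map $(q,t)\mapsto(q,\partial_qG_\epsilon)$ thus defines a smooth family of proper Lagrangian immersions $j_\epsilon\co\bR^n\to T^*\bR^n$, with momentum coordinates
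\begin{equation}\label{eq:j}
(\xi_v,\xi_w)=\gamma(t)=\Big(\frac{t^3}{3}-t,\ t^2\Big),\qquad \xi_x=2tx,\qquad \xi_y=-2ty.
\end{equation}
The curve $\gamma$ has a single node, at $t=\pm\sqrt3$. In the absence of the variables $x$ and $y$, the image of $j_0$ is its conormal bundle, a deformation of the open Whitney umbrella studied by Givental \cite{givental}.

\begin{lem}
Each $j_\epsilon$ has exactly one double point, and that of $j_0$ is transverse.
\end{lem}

\begin{proof}
If $(q,t)$ and $(q,t')$ are distinct points with the same image, then \eqref{eq:j} gives $t=-t'=\pm\sqrt3$ and $x=y=0$. Equation \eqref{eq:Z} then gives $w=0$ and $v=\epsilon/2$.

At a point of $Z_0$ with $q=0$, the tangent plane consists of the vectors for which $(\dot\xi_v,\dot\xi_w)$ is parallel to $\gamma'(t)$, $(\dot v,\dot w)$ is orthogonal to $\gamma'(t)$, $\dot\xi_x=2t\dot x$, and $\dot\xi_y=-2t\dot y$. The vectors $\gamma'(\pm\sqrt3)=(2,\pm2\sqrt3)$ are independent, so the two planes are transverse.
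\end{proof}

Let $\Pi=\{q=0,\ \xi_x=\xi_y=0\}$ be the isotropic plane with coordinates $(\xi_v,\xi_w)$. Its inverse image under $j_0$ is the $t$-axis, which maps to $\gamma$. For $s>0$, the map
\begin{equation}
\delta_s(v,w,x,y;\xi_v,\xi_w,\xi_x,\xi_y)=(s^2v,s^2w,sx,sy;\xi_v,\xi_w,s\xi_x,s\xi_y)
\end{equation}
multiplies $\omega$ by $s^2$, and converges to the projection onto $\Pi$ as $s\to0$. If we also write $\delta_s(t,\lambda,x,y)=(t,s^2\lambda,sx,sy)$, then
\begin{equation}\label{eq:scale}
\delta_s\circ j_\epsilon=j_{s^2\epsilon}\circ\delta_s.
\end{equation}

\subsection{Removing the double point}
We now take $\epsilon=1$. Over the half-space $v>0$, the substitution $\theta=v^{1/3}(t+w/v)$ gives
\begin{equation}\label{eq:normal}
G_1=\frac{\theta^3}{3}-\theta\rho(q)+h(q),\qquad
\rho=v^{-1/3}\Big(1+v+\frac{w^2}{v}-|x|^2+|y|^2\Big),
\end{equation}
where $h$ is smooth. The function $v^{-1/3}+v^{2/3}$ tends to infinity at both ends of $(0,\infty)$, and its only critical point is a non-degenerate minimum at $v=1/2$, with value $\rho_*>0$. It can therefore be written as $\rho_*+\kappa(v)^2$ for an increasing diffeomorphism $\kappa\co(0,\infty)\to\bR$. The functions
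\begin{equation}
X=v^{-1/6}x\in\bR^{p-1},\qquad Y=\big(\kappa(v),\,v^{-2/3}w,\,v^{-1/6}y\big)\in\bR^{n-p+1}
\end{equation}
are global coordinates on the half-space, and
\begin{equation}\label{eq:quadratic}
\rho=\rho_*-|X|^2+|Y|^2.
\end{equation}

\begin{lem}\label{lem:modelindex}
The disc $D\subset\Pi$ bounded by $\gamma|_{[-\sqrt3,\sqrt3]}$ is a disc of area $0$ and index $p$ at the double point of $j_0$.
\end{lem}

\begin{proof}
The area vanishes because $\Pi$ is isotropic. Since the source and target are contractible, continuity and \eqref{eq:scale} allow us to compute the index for $j_1$ instead, using any path from the preimage with $t<0$ to the one with $t>0$. By \eqref{eq:normal}, these preimages lie on the sheets generated by $F_+$ and $F_-$ respectively, where $F_\pm=h\pm\frac23\rho^{3/2}$. The sheets are joined along $\rho=0$, which is non-empty because $p\geq2$. Their difference has Morse index $p-1$ by \eqref{eq:quadratic}, so Lemma \ref{lem:cusp} applies.
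\end{proof}

The next step is an instance of the handle used in \cite{rizell,haug}. We lower the critical value of $\rho$ by the method of \cite[\S3]{milnor}.

\begin{lem}\label{lem:pinch}
There is a closed ball $K\subset\bR^n$ and a proper Lagrangian embedding $j'$ of $\bR^n\#(S^p\times S^{n-p})$, with the connected sum formed inside $K$, which agrees with $j_1$ outside $K$.
\end{lem}

\begin{proof}
Choose a compactly supported function $m\co[0,\infty)\to[0,\infty)$ which is constant near $0$, with $m(0)>\rho_*$ and $-1<m'\leq0$. For $\sigma\in[0,1]$, define
\[
\rho_\sigma=\rho-\sigma\,m(|X|^2+2|Y|^2).
\]
The derivative of this function with respect to $|X|^2$ is negative, and the derivative with respect to $|Y|^2$ is positive. Its only critical point is therefore $X=Y=0$.

Replace $\rho$ by $\rho_\sigma$ in \eqref{eq:normal}. This changes $G_1$ only over a compact subset of the half-space. The fibrewise critical set $Z^\sigma$ of the new family is given there by $\theta^2=\rho_\sigma$. Since $\rho_1(0)<0$, the set $Z^1$ is cut out regularly, and we obtain a proper Lagrangian immersion $j'$ of $Z^1$ which agrees with $j_1$ outside a compact set. Over $v>0$, it is
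\[
(q,\theta)\mapsto(q,\,dh-\theta\,d\rho_1).
\]
A double point in this region would be a critical point of $\rho_1$ with positive value, and there is none. As $j_1$ has no double points over $v\leq0$, the map $j'$ is an embedding.

It remains to identify $Z^1$. The union of the sets $Z^\sigma\times\{\sigma\}$ is a smooth cobordism from $Z^0=Z_1$ to $Z^1$, which is a product outside a compact set. The function $\sigma$ has one critical point on it, near which
\[
\sigma=\frac{\rho_*-\theta^2-|X|^2+|Y|^2}{m(0)}.
\]
Choose a gradient-like vector field which equals $\partial_\sigma$ outside a compact subset of $\{v>0\}$ and is invariant under orthogonal transformations of $Y$. It exhibits $Z^1$ as the result of surgery on the $(p-1)$-sphere
\[
S=Z_1\cap\{Y=0\}=Z_1\cap\{v=1/2,\ w=0,\ y=0\}.
\]
By invariance, the framing is $dY$, which differs along $S$ from $(dv,dw,dy)$ by a constant matrix.

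Put $\lambda'=\lambda+t$. Equation \eqref{eq:R} gives
\[
R(t)\begin{pmatrix}v-1/2\\ w\end{pmatrix}
=\begin{pmatrix}3/2-t^2/2-|x|^2+|y|^2\\ \lambda'\end{pmatrix}.
\]
In the coordinates $(t,\lambda',x,y)$ on $Z_1$, the sphere $S$ is thus the ellipsoid $t^2/2+|x|^2=3/2$ in the linear subspace $\lambda'=y=0$. Its framing differs from the standard framing of this ellipsoid by the matrix $R(t)$. This matrix depends only on $t$, so it defines a null-homotopic map on $S$. Surgery on an unknotted $(p-1)$-sphere with its standard framing is connected sum with $S^p\times S^{n-p}$, and we take $K$ large enough to contain the entire construction.
\end{proof}

\subsection{Compressing the modification}
The function $|\gamma(t)|^2=t^2+t^4/3+t^6/9$ increases with $|t|$. Hence, if $\Sigma\subset\Pi$ is a closed round disc centred at the origin, then $j_0^{-1}(\Sigma)$ is an interval in the $t$-axis. We fix such a disc, large enough that its interior contains $D$, as well as the projections to $\Pi$ of $j_1(K)$ and of the part of $j'$ which replaces it.

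\begin{prop}\label{prop:local}
For every neighbourhood $\cU$ of $\Sigma$ in $T^*\bR^n$, the immersion $j_0$ can be modified within a compact subset of $\cU$ to give a Lagrangian embedding of $\bR^n\#(S^p\times S^{n-p})$. The connected sum is formed in a ball contained in $j_0^{-1}(\cU)$.
\end{prop}

\begin{proof}
Choose open sets $\Sigma\subset\cU_1\Subset\cU_2\Subset\cU$, and a function $\chi$ on $\bR^n$ which equals $1$ on $j_0^{-1}(\cU_2)$ and has compact support in $j_0^{-1}(\cU)$. Fix an immersed Weinstein neighbourhood of $j_0$ over a large ball containing this support. For small $\epsilon$, the immersion $j_\epsilon$ is there a reparametrisation of the graph of an exact form $d\phi_\epsilon$, with $\phi_\epsilon\to0$ smoothly as $\epsilon\to0$.

Let $\hat\jmath_\epsilon$ be the immersion given by the graph of $d(\chi\phi_\epsilon)$. It is a small, compactly supported perturbation of $j_0$, so it has exactly one double point, which lies in $\cU_1$. For small $\epsilon$, the parts of $\hat\jmath_\epsilon$ and of $j_\epsilon$ lying in $\cU_1$ coincide.

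Write $\epsilon=s^2$. By \eqref{eq:scale}, the embedded Lagrangian $\delta_s\circ j'$ is obtained from $j_\epsilon$ by replacing the image of the ball $\delta_s(K)$. By our choice of $\Sigma$, both the piece removed and the piece inserted lie in $\cU_1$ when $s$ is small. We can therefore make the same replacement in $\hat\jmath_\epsilon$. The result has no double points in $\cU_1$, where it agrees with $\delta_s\circ j'$, and none elsewhere.
\end{proof}

\section{From the model to an arbitrary double point}\label{sec:implant}

We use the relative form of Gromov's $h$-principle for isotropic immersions; see \cite[\S3.4.2]{PDR} and \cite{EM}. The idea of making a disc of area zero isotropic also enters the Whitney trick of \cite{caps}.

\begin{thm}[Gromov]\label{thm:gromov}
Let $V$ be a compact manifold of dimension less than $n$, and let $g\co V\to M^{2n}$ be a smooth map which is an isotropic immersion near a subpolyhedron $A$. Assume that $[g^*\omega]=0$ in $H^2(V,A;\bR)$, and that $dg$ extends from a neighbourhood of $A$ to an injective bundle map $TV\to g^*TM$ with isotropic image. Then $g$ is homotopic, relative to a neighbourhood of $A$, to an isotropic immersion.
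\end{thm}

\begin{prop}\label{prop:implant}
In the setting of Theorem \ref{thm:surgery}, assume that $p\geq2$. There is a symplectic embedding $\psi\co\cU\to M$ of a neighbourhood of $\Sigma$, which takes the double point of $j_0$ to $b$, and identifies the part of $j_0$ lying in $\cU$ with the part of $\iota$ lying in $\psi(\cU)$.
\end{prop}

\begin{proof}
Let $(u,c)$ be the given disc. Write $I=j_0^{-1}(\Sigma)$ and $\Gamma=j_0(I)$. We define $\psi$ successively near the node, near $\Gamma$, and near $\Sigma$.

\emph{Step 1: the source.} A transverse pair of Lagrangians has a standard Darboux chart. There is thus a symplectomorphism $\psi_0$ from a neighbourhood of the node to a neighbourhood of $b$, taking the branches through $t=-\sqrt3$ and $t=\sqrt3$ to the branches at the beginning and the end of $c$. Near these two points of $\bR^n$, it determines a map $e$ to $L$ with $\iota\circ e=\psi_0\circ j_0$.

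Since $n\geq3$, we can extend $e$ along $I$ as an embedded arc which avoids the preimages of the other double points, and whose restriction to $[-\sqrt3,\sqrt3]$ is homotopic to $c$. We may then assume that this restriction is $c$. To extend $e$ to a neighbourhood of $I$, we must extend a normal framing over this interval from its ends. The only obstruction is compatibility of orientations.

Consider the two loops of Lagrangian planes which define $\mu(D)$ and $\mu(u)$, with their positive turns identified by $d\psi_0$. Both loops have index $p$, so the corresponding real vector bundles over the circle have the same first Stiefel--Whitney class. The identification over the positive turns therefore extends over the whole circle, which is the required compatibility. We obtain an embedding $e$ of a ball containing $I$ into $L$.

\emph{Step 2: a neighbourhood of $\Gamma$.} By Weinstein's theorem, $j_0$ and $\iota\circ e$ extend to symplectic immersions $W_0$ and $W$, defined near $I$ in the cotangent bundle of this ball. Near each of the points $t=\pm\sqrt3$, the germ
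\[
\Theta=W^{-1}\circ\psi_0\circ W_0
\]
is symplectic and fixes the zero section pointwise. Conjugation by fibrewise rescaling connects it to the identity through germs with the same properties. The generating Hamiltonians can be chosen to vanish, together with their differentials, along the zero section. Cutting them off, we extend the two germs to a symplectomorphism $\Theta$ defined near all of $I$ and fixing the zero section.

The formula $\psi_1=W\circ\Theta\circ W_0^{-1}$ now defines a symplectic map near $\Gamma$, because both branches of $W_0^{-1}$ give $\psi_0$ near the node. It is injective on $\Gamma$, and $\iota^{-1}(\psi_1(\Gamma))=e(I)$. On a small neighbourhood of $\Gamma$, it is therefore an embedding which identifies $j_0$ with $\iota$.

\emph{Step 3: the isotropic disc.} The disc $\Sigma$ deformation retracts to $\Gamma\cup D$. We can thus extend $\psi_1$ from a neighbourhood of $\Gamma$ in $\Sigma$ to a smooth map $g\co\Sigma\to M$ whose restriction to $D$ is homotopic to $u$ relative to the boundary. The group $H^2(\Sigma,\Gamma;\bR)$ is detected by integration over $D$. Since $\omega(u)=0$, the class of $g^*\omega$ in this group vanishes.

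The differential $d\psi_1$ trivialises $g^*TM$ near $\Gamma$, and takes the loop defining $\mu(D)$ to the loop defining $\mu(u)$. Along $\partial D$, it differs from a trivialisation over $D$ by a loop of symplectic matrices of degree
\[
\tfrac12\big(\mu(u)-\mu(D)\big)=0.
\]
Hence $d\psi_1$ extends to an isomorphism of symplectic vector bundles
\[
\Phi\co T\bC^n|_\Sigma\to g^*TM.
\]
Applying Theorem \ref{thm:gromov} to the restriction of $\Phi$ to $T\Sigma$, we deform $g$ to an isotropic immersion, keeping it fixed near $\Gamma$.

Hamiltonian perturbations of the restrictions of $g$ to small discs move any given point in every direction, so general position holds among isotropic immersions. As $4<2n$ and $2+n<2n$, a perturbation away from $\Gamma$ makes $g$ an embedding which meets $\iota(L)$ only along $\Gamma$. We carry $\Phi$ along during these deformations.

\emph{Step 4: a neighbourhood of $\Sigma$.} The space of isotropic $2$-frames in $\bC^n$ is homotopy equivalent to $U(n)/U(n-2)$, which is $2$-connected for $n\geq3$. The maps $\Phi|_{T\Sigma}$ and $dg$ are therefore homotopic relative to a neighbourhood of $\Gamma$. Lifting the homotopy, we may assume that $\Phi$ extends $dg$.

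Choose a smooth embedding of a neighbourhood of $\Sigma$ which equals $\psi_1$ near $\Gamma$ and has $1$-jet $(g,\Phi)$ along $\Sigma$. It pulls back $\omega$ to a form which is standard at the points of $\Sigma$ and near $\Gamma$. The relative Moser argument corrects it to a symplectic embedding $\psi$, without changing it on $\Sigma$ or near $\Gamma$. Finally, $\Sigma$ meets both the image of $j_0$ and $\psi^{-1}(\iota(L))$ only in $\Gamma$. In a sufficiently small neighbourhood $\cU$ of $\Sigma$, both sets thus lie in the region where $\psi=\psi_1$, and there they agree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:surgery}]
By \eqref{eq:reverse}, we may assume that $p\geq2$. Shrink the neighbourhood $\cU$ of Proposition \ref{prop:implant} so that it is convex, and so that $j_0^{-1}(\cU)$ lies in a ball whose image under $e$ contains no preimage of another double point. Transporting the modification of Proposition \ref{prop:local} by $\psi$ gives $\iota'$. This map differs from the composition of $\iota$ with the collapse map only within $\psi(\cU)$, where linear interpolation provides a homotopy.
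\end{proof}

\section{From immersions to embeddings}\label{sec:h}

To apply Theorem \ref{thm:surgery}, we need immersions whose double points have controlled indices. We obtain them by following the proof of \cite[Theorem 1.1]{EEMS} and recording the indices.

Write $I(f)$ for Whitney's self-intersection number. It is an integer if $n$ is even and $L$ is oriented, and a residue modulo $2$ otherwise. A \emph{conical point} of a Lagrangian map is a point near which, in a Darboux chart, the map is the cone over an embedded Legendrian sphere in $S^{2n-1}$, called its link. The following result of \cite{caps} is stated in this form as \cite[Theorem 3.6]{EEMS}.

\begin{thm}[Eliashberg--Murphy]\label{thm:caps}
Let $M$ be simply connected of dimension $2n\geq8$, let $L$ be closed and connected, and let $f\co L\to M$ be a Lagrangian immersion with one conical point. If the link is loose and $I(f)=0$, then $f$ is homotopic, relative to a neighbourhood of this point, to a Lagrangian embedding with a conical point.
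\end{thm}

We need only one class of loose Legendrians. Take a connected Legendrian of dimension at least $2$, and push the lower sheet of its front, next to a cusp edge, through the upper sheet over a non-empty domain. The result is loose by a theorem of Murphy \cite{murphy}; see \cite[Remark 2.4]{EEMS}.

\begin{prop}\label{prop:indices}
Let $M$ and $L$ be as in Theorem \ref{thm:caps}, and let $f\co L\to M$ be a Lagrangian immersion. There is an integer $d$ with the following property. Suppose that $m_0\geq1$, $m_1\geq0$, and $m_0-m_1=d$, where the equality is only required modulo $2$ if $n$ is odd or $L$ is not orientable. Then $f$ is homotopic to a self-transverse Lagrangian immersion with exactly $m_0+m_1$ double points, of which $m_0$ bound discs of index $2$ and $m_1$ bound discs of index $3$.
\end{prop}

\begin{proof}
The sphere $\bR^n\cap S^{2n-1}$ is the standard Legendrian unknot. We can therefore choose a contact embedding $J^1\bR^{n-1}\to S^{2n-1}$ under which it corresponds to a flying saucer front whose lower and upper sheets have heights $0$ and $1$ over a ball $B\subset\bR^{n-1}$. Passing to symplectisations gives a symplectic embedding
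\[
T^*\big((0,\infty)\times\bR^{n-1}\big)\to\bC^n\setminus\{0\}.
\]
If $(r,z)$ are the coordinates on the base, the cone over the Legendrian sheet with front $\phi(z)$ corresponds to the graph of $d(r\phi)$. Over $(0,\infty)\times B$, the Lagrangian $\bR^n$ thus consists of the two sheets generated by $F_+=r$ and $F_-=0$.

Choose a function $\phi\geq0$ with compact support in the interior of $B$. We require its critical points in $\{\phi>0\}$ to be non-degenerate, to have values greater than $1$, and to consist of $m_0$ maxima and $m_1$ saddles of index $n-2$. Such a function is obtained from a handlebody in $B$ with $m_0$ handles of index $0$ and $m_1$ of index $1$. Choose also a compactly supported function $\beta\geq0$ on $(0,\infty)$ such that
\begin{gather*}
\beta=0\text{ on }(0,1],\qquad \beta''>0\text{ on }(1,2],\\
\beta'\geq1\text{ on }[2,4],\qquad \beta(r)=r\text{ on }[3,4].
\end{gather*}
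Replacing $F_-$ by $\beta(r)\phi(z)$ gives a Lagrangian immersion $J$, which is obtained from $\bR^n$ by a compactly supported regular homotopy. Its double points are the critical points of $r-\beta(r)\phi(z)$, that is, the solutions of
\begin{equation}
\beta'(r)\phi(z)=1,\qquad \beta(r)\,d\phi(z)=0.
\end{equation}
The first equation forces $\beta(r)>0$ and $\phi(z)>0$. Hence $z$ is one of the chosen critical points, and $0<\beta'(r)<1$. Each such $z$ gives exactly one solution with $r\leq4$, which has $1<r<2$. The Hessian there has diagonal blocks $-\beta''\phi$ and $-\beta\operatorname{Hess}\phi$, and no mixed terms. Its Morse index is $1$ for a maximum of $\phi$, and $2$ for a saddle. By Lemma \ref{lem:cusp}, these double points bound discs of index $2$ and $3$ respectively. For generic $\beta$, the double points with $r>4$ are also transverse.

Over $3\leq r\leq4$, the immersion $J$ is a cone, whose link is obtained by pushing the lower sheet of the saucer through the upper one. This link is loose. We cut $J$ along this region and extend each half conically. The inner half gives an immersion $P$ of $\bR^n$ which is conical outside a compact set, and has the $m_0+m_1$ double points just described. The outer half gives an immersion $C$ with a conical point at the origin, which agrees with $\bR^n$ outside a compact set.

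Perturb $f$ to be self-transverse, and choose a Darboux chart in which its image is $\bR^n$. After rescaling, we may insert $J$ or $C$ in this chart, obtaining maps $f_J$ and $f_C$ homotopic to $f$. In the oriented even-dimensional case, the sign of a double point of $P$ alternates with the Morse index. Invariance of the self-intersection number under regular homotopy gives
\[
I(f)=I(f_J)=I(f_C)\pm(m_0-m_1),
\]
with a sign which is independent of $m_0$ and $m_1$. We can thus choose $d$ so that our hypothesis implies $I(f_C)=0$.

Theorem \ref{thm:caps} now deforms $f_C$ to an embedding with the same conical point. Replacing a small neighbourhood of the vertex by a rescaled copy of $P$ gives the desired immersion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:h}]
Let $\pi\co L_k\to L$ be the collapse map. The bundle $TL_k$ is stably isomorphic to $\pi^*TL$. Moreover, $\pi$ has a stable right inverse, because the attaching map of the top cell of a product of spheres has trivial suspension. Hence $\pi^*$ is injective on cohomology and on $K$-theory. Complex vector bundles of rank $n$ on an $n$-manifold are determined by their stable classes, so a Lagrangian embedding homotopic to $f_k$ implies \eqref{eq:formal}. Equation \eqref{eq:euler} is necessary because the normal bundle of a Lagrangian is its cotangent bundle.

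Now assume \eqref{eq:formal}. By the theorem of Gromov and Lees \cite{PDR,lees}, this is precisely the condition for $f$ to be homotopic to a Lagrangian immersion. Apply Proposition \ref{prop:indices} with any admissible $(m_0,m_1)$. By \eqref{eq:sphere} and our assumption on $p$, the first $m_0$ double points also bound discs of index $p$. Adding spheres of Chern number $0$ and using \eqref{eq:dense}, we can make the area of any of these discs, or of the discs of index $3$, arbitrarily small without changing its index.

We apply Lemma \ref{lem:area} and Theorem \ref{thm:surgery} to the double points one at a time. Each surgery changes the immersion only in a ball, off which the boundary paths of the remaining discs can be homotoped. The remaining double points therefore still bound discs of the same indices, whose areas can again be made arbitrarily small. We end with a Lagrangian embedding of
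\begin{equation}\label{eq:result}
L\ \#\ m_0\,(S^p\times S^{n-p})\ \#\ m_1\,(S^3\times S^{n-3})
\end{equation}
homotopic to the composition of $f$ with the collapse map. Taking $m_1=0$ and $m_0=k\equiv d$ modulo $2$ proves (2).

In case (1), both $n$ and $p$ are even, so the manifold \eqref{eq:result} has Euler characteristic $\chi(L)+2d$. Since it is embedded, we have
\[
f_*[L]\cdot f_*[L]=(-1)^{n/2}\big(\chi(L)+2d\big).
\]
As $\chi(L_k)=\chi(L)+2k$, Equation \eqref{eq:euler} says that $d=k$, and we may take $(m_0,m_1)=(k,0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:groups}]
Embed a finite presentation complex of the given group in $\bR^{n+1}$, and let $L$ be the boundary of a smooth regular neighbourhood. It is stably parallelisable and has the given fundamental group. If $n$ is even, then $n\geq6$ and $\chi(L)$ is even. In this case we add copies of $S^3\times S^{n-3}$ until $\chi(L)=-2k$ for some $k\geq1$.

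The bundle $TL\otimes\bC$ is trivial, so a constant map satisfies \eqref{eq:formal}, and also \eqref{eq:euler} when $n$ is even. The preceding proof used simple connectivity of $M$ only in Proposition \ref{prop:indices}, which we may now apply inside a Darboux ball. Taking $p=2$, we obtain a null-homotopic Lagrangian embedding of some $L_k$ in $M$, and $\pi_1(L_k)=\pi_1(L)$.
\end{proof}

\section{The case of plumbings}\label{sec:plumbing}

In an exact manifold, spheres cannot be used to correct the area. We use instead a Morse function with two critical points of different indices on the same level.

\begin{proof}[Proof of Theorem \ref{thm:plumbing}]
Set $n=k+l$, and let $F$ be the sum of the height functions on the unit spheres $S^k$ and $S^l$. It has a minimum $m_-$, a maximum $m_+$, and two further critical points $a$ and $b$, of indices $k$ and $l$, with $F(a)=F(b)$. After a diffeomorphism of $Q$, we may assume that the plumbing is performed at $m_\pm$. Then $M$ contains a neighbourhood of the zero section of $T^*Q$, in which the two other cores $S_\pm$ appear as the cotangent fibres at $m_\pm$.

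Let $Q'$ be the graph of $\epsilon\,dF$ for small $\epsilon>0$. In Morse coordinates at $m_\pm$, the Lagrangians $Q$, $Q'$ and $S_\pm$ are
\[
\bR^n,\qquad (1\mp i\epsilon)\bR^n,\qquad i\bR^n.
\]
The lines $(1\mp i\epsilon)\bR$ and $i\bR$ meet the upper half-plane in two rays. Rounding the corner between them gives an embedded curve $\zeta_\pm$ in the open upper half-plane. The corresponding surgery handle $\zeta_\pm\cdot S^{n-1}$ is an embedded Lagrangian disjoint from $\bR^n$. Performing these two surgeries on $Q'\cup S_-\cup S_+$, we obtain an embedded Lagrangian
\[
Q''\cong Q\,\#\,S^n\,\#\,S^n\cong Q
\]
which meets $Q$ transversely in $a$ and $b$, and nowhere else.

Choose a path from $b$ to $a$ in $Q$ which avoids the surgery regions. The fibrewise segments between this path and its lift to $Q'$ sweep out a bigon in $T^*Q$ of area $\pm\epsilon(F(a)-F(b))=0$.

Next, choose Darboux coordinates at $a$ in which $Q=\bR^n$ and $Q''=i\bR^n$. Perform ordinary surgery there, using a curve $\zeta$ which rounds the corner of the first quadrant. This gives an immersion of $Q\#Q$ whose only double point is $b$; the choice of orientations is immaterial because $Q$ has an orientation-reversing diffeomorphism. The bigon becomes a disc $u$ at $b$, whose area tends to $0$ with the size of the handle.

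To compute $\mu(u)$, orient the boundary so that it leaves $b$ along $Q$ and returns along $Q''$, and count crossings with the vertical distribution of $T^*Q$. Along a path $\zeta(s)e_1$ through the handle, the tangent plane is
\[
\zeta'(s)\bR\oplus\zeta(s)\bR^{n-1}.
\]
The last $n-1$ factors rotate by $\pi/2$ and the first by $-\pi/2$. The handle therefore contributes one less than the positive turn from $T_aQ$ to $T_aQ''$, which is $k-1$ by Lemma \ref{lem:turn}. The same lemma shows that the positive turn from $T_bQ''$ to $T_bQ$ contributes $n-l$. There are no other crossings, so \eqref{eq:reverse} gives
\[
\mu(\bar u)=n-(k-1)-(n-l)=l-k+1.
\]

If the handle at $a$ is sufficiently small, Lemma \ref{lem:area} makes the area of $\bar u$ vanish. Theorem \ref{thm:surgery} then produces an embedded Lagrangian diffeomorphic to $Q\#Q\#(S^{l-k+1}\times S^{2k-1})$. It is simply connected, and hence exact.
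\end{proof}

\end{document}
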